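# Quantum commitments from any hard quantum extrapolation problem

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that quantum bit commitments exist if and only if quantum extrapolation is hard. In this task one receives half of an efficiently preparable pure state and must turn the joint state into the canonical purification of the other half. Qian, Raizes and Zhandry [Eurocrypt 2025] introduced the task and asked whether its hardness yields any cryptography. Commitments were previously known to follow when the input is classical or cloneable, or when the target is itself efficiently preparable. We need no such restriction, and we assume only that efficient adversaries fail with inverse-polynomial probability.

Our construction rests on the local analysis of polar codes by Błasiok, Guruswami and Sudan, which gives exponentially small error at polynomial block length. We use it to turn a noticeable amount of pseudoentropy into a commitment. An attack on this commitment then shows that the marginals of the given state are close to Gibbs states of efficient Hamiltonians. The main new step is an algorithm that extrapolates such Gibbs states, one qubit at a time, at any polynomial inverse temperature.

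We also show that commitments exist exactly when the Petz recovery map of some efficient channel is hard to implement on average. This is a quantum counterpart of the Impagliazzo–Luby theorem on distributionally one-way functions.

## 1 Introduction

One-way functions are regarded as the minimal assumption of classical cryptography for two reasons: (1) they suffice for a large body of constructions, and (2) without them every efficient sampling process can be inverted and extrapolated [IL89, IL90]. In quantum cryptography the leading candidate for this role is the *EFI pair*, a pair of efficiently preparable states that are statistically far but computationally indistinguishable. The analogue of (1) is well developed, since EFI pairs are equivalent to commitments and give secure multiparty computation [Yan22, BCQ23]. The analogue of (2) has been known only in special cases.

In this paper we prove the analogue of (2) in the general form proposed by Qian, Raizes and Zhandry [QRZ25].

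### 1.1 Background

Suppose a challenger prepares a state with Schmidt decomposition $\sum_i\alpha_i|a_i\rangle|b_i\rangle$ and hands over the second register. *Quantum extrapolation* asks for an operation on that register which produces $\sum_i\alpha_i|a_i\rangle|\bar a_i\rangle$, where the bar denotes complex conjugation. An unbounded algorithm can always do this. It was shown in [QRZ25] that the task is hard if commitments exist, and the converse was left open.

Two kinds of partial converse are known. The first restricts the input. Commitments follow from the hardness of a variant in which the adversary's input is classical or cloneable [QRZ25], and for classical inputs weak hardness suffices [KT25]. The second restricts the target. If two purifications of nearly the same state are *both* efficiently preparable, and it is hard to pass from one to the other, then commitments exist [BEM+23, BQSY24]. Neither covers the general problem, where the input is entangled with the challenger and no efficient way to prepare the target is known.

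### 1.2 Our results

1. Every quantum extrapolation problem on which efficient adversaries fail with inverse-polynomial probability yields an EFI pair. This answers the question of [QRZ25].
2. EFI pairs exist if and only if some efficient channel, with an efficient prior, has a Petz recovery map that is hard to implement on average. For this problem and for extrapolation, weakly hard instances exist if and only if strongly hard ones do.
3. Given the time evolution of an arbitrary Hamiltonian, the Petz map that restores one erased qubit of its Gibbs state can be applied coherently. The cost is polynomial in the number of qubits, the inverse temperature and the inverse error.

The third result is unconditional and is used to prove the first. The Petz map algorithm of [GLM+22] works from block-encodings of the states, and its cost grows with their inverse eigenvalues, which are exponentially large here.

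As in [BCQ23], adversaries are non-uniform and may have quantum advice. Our construction of the EFI pair is uniform, but its security reduction uses advice. We make no claim about security against uniform adversaries only.

### 1.3 Techniques

We start from the method of [BGN+18, BGS18], which derives the long-run behavior of Arıkan's martingale from properties of a single step. The insight of [BGS18] is that if, near the boundary, one step raises the current value to a power with constant probability, then polynomial block length and exponentially small error hold simultaneously. We need both. Our entropy gaps are inverse polynomial, and the error becomes a loss in security.

Suppose $\rho$ is indistinguishable from a state $\tilde\rho$ of noticeably larger entropy. Masking by random Pauli operators turns the two states into binary-input channels of different capacities. By polarization, some synthetic channel is almost perfect when built from $\rho$ and almost useless when built from $\tilde\rho$. Its two outputs, built from $\rho$, form an EFI pair. This requires polarization at both ends, for quantum outputs of any dimension, and we prove it by tracking the smaller of fidelity and trace distance.

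That pseudoentropy gives cryptography is not itself new. Arguments by flattening and extraction appear in [HILL99, KT24, BJ24, CCC+25], and could presumably be adapted to this step. Polarization gives a short, self-contained proof of the form we need.

It remains to extrapolate when there is no pseudoentropy. A maximum-entropy argument, of the kind used in [TTV09, VZ12, LRS15, CCL+17], shows that every state is indistinguishable from the Gibbs state of an efficient Hamiltonian. It also shows that any statistical distance between the two forces an entropy gap. So without EFI pairs the two states are close.

Finally, we factor extrapolation into steps that each restore one qubit. Each step is the isometry in the polar decomposition of a matrix whose singular values range over exponentially many orders of magnitude. We write the isometry as a sum of resolvents, one per scale, and cap the Gibbs weights at a polynomial multiple of that scale. Capping alone can create spurious small singular values. We add a small dissipative term to the resolvent, which suppresses it on the capped subspace and makes the error small in a norm weighted by the state.

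## 2 Main Definitions and Results

We write $D(\rho,\sigma)=\frac12\|\rho-\sigma\|_1$ for trace distance, $F(\rho,\sigma)=\|\sqrt\rho\sqrt\sigma\|_1$ for fidelity, and $S$ for von Neumann entropy in bits. The operator and Hilbert–Schmidt norms are $\|\cdot\|$ and $\|\cdot\|_2$. For a matrix $G$ put $|G\rangle\!\rangle=\sum_{a,b}G_{ab}|a\rangle|b\rangle$. If $\rho$ is a state on a register $\mathsf A$, its *canonical purification* is $|\sqrt\rho\rangle\!\rangle$, on $\mathsf A$ and a second register $\mathsf A'$. Appendix C collects the standard facts we use.

### 2.1 Channels and Polarization

In this subsection a *channel* $W$ is a pair of states $W(0),W(1)$. We write $D(W)$ and $F(W)$ for their trace distance and fidelity, and $H(W)$ for the conditional entropy of a uniform input bit given the output. Put
$$Z(W)=\min\{F(W),D(W)\}.$$

**Definition 2.1** (Arıkan transforms [Arı09, WG13]). With addition modulo 2,
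$$W^-(u)=\tfrac12\sum_v W(u+v)\otimes W(v),\qquad W^+(v)=\tfrac12\sum_u|u\rangle\langle u|\otimes W(u+v)\otimes W(v).$$
For $w\in\{+,-\}^t$, the channel $W^w$ is obtained by applying the transforms named by $w$ in order.

**Lemma 2.2** (Local polarization). *Every channel $W$ satisfies the following.*

1. *(Martingale) $H(W^-)+H(W^+)=2H(W)$.*
2. *(The two ends) $H(W)\le\sqrt{2F(W)}$ and $1-H(W)\le\sqrt{2D(W)}$.*
3. *(Strong suction) Both $Z(W^+)$ and $Z(W^-)$ are at most $2Z(W)$, and one of them is at most $Z(W)^2$.*
4. *(Escape from the middle) $Z(W^w)\le 1/64$ for some $w\in\{+,-\}^5$.*

This is proved in Appendix B. As in [BGS18], the local statement implies a global one, which we prove in Appendix A.

**Theorem 2.3** (Local to global). *There are absolute constants $c,C>0$ such that, with $\theta_t=2^{-2^{ct}}$, every channel $W$ and every $t$ satisfy*
$$\Pr_{w\in\{+,-\}^t}[Z(W^w)>\theta_t]\le C2^{-ct}.$$

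**Corollary 2.4.** *There is an absolute constant $C'$ such that if $H(\tilde W)\ge H(W)+\gamma$ with $\gamma>0$, and $t\ge C'\log(2/\gamma)$, then some $w\in\{+,-\}^t$ has $F(W^w)\le\theta_t$ and $D(\tilde W^w)\le\theta_t$.*

*Proof.* By parts 1 and 2 of Lemma 2.2, $\Pr[D(W^w)\le\theta_t]\le H(W)+\sqrt{2\theta_t}$. With $e_t=C2^{-ct}+\sqrt{2\theta_t}$, Theorem 2.3 then gives
$$\Pr[F(W^w)\le\theta_t]\ge1-H(W)-e_t.$$
Symmetrically, $\Pr[D(\tilde W^w)\le\theta_t]\ge H(\tilde W)-e_t$. Since $e_t=O(2^{-ct})$, these probabilities sum to more than 1 when $C'$ is large enough. ∎

### 2.2 Pseudoentropy and Gibbs States

Circuits are unitary and use Clifford+T gates, so that they can be controlled exactly. The *size* of a circuit bounds both its gates and its qubits. A circuit prepares a mixed state by designating some qubits as output.

**Definition 2.5.** An *adversary of size $T$* is a circuit of size $T$ whose non-input qubits start in an arbitrary advice state. Two states are *$(T,\nu)$-indistinguishable* if every such adversary accepts them with probabilities differing by at most $\nu$. An adversary with a $\pm1$ output defines an observable $O$, for which $\operatorname{tr}O\rho$ is the expected output on $\rho$. For a given number of input qubits, $\mathcal O_T$ is the convex hull of these observables and their negatives.

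The set $\mathcal O_T$ is compact, and its elements have norm at most 1. Our first lemma is the cryptographic consequence of Corollary 2.4.

**Lemma 2.6** (Pseudoentropy gives a pair). *A polynomial-time algorithm takes circuits for states $\rho_1,\dots,\rho_r$, and integers $1/\gamma$ and $k$ in unary. It outputs a polynomially bounded integer $p$ and circuits for states $\xi_0,\xi_1$ such that:*

1. *$D(\xi_0,\xi_1)\ge1-2^{-k}$.*
2. *If some $\rho_i$ is $(T+p,\nu)$-indistinguishable from a state $\tilde\rho$ with $S(\tilde\rho)\ge S(\rho_i)+\gamma$, then $\xi_0$ and $\xi_1$ are $(T,\,p\nu+2^{-k})$-indistinguishable.*

The state $\tilde\rho$ need not be efficiently preparable. The next lemma supplies a candidate for it.

**Lemma 2.7** (Gibbs models). *For every $m$-qubit state $\rho$, every $T\ge m$ and every $\nu>0$, there are $K\in\mathcal O_T$ and $0\le\beta\le m/\nu$ such that $\tilde\rho=e^{-\beta K}/\operatorname{tr}e^{-\beta K}$ is $(T,\nu)$-indistinguishable from $\rho$ and*
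$$S(\tilde\rho)-S(\rho)\ge\tfrac12\|\rho-\tilde\rho\|_1^2 .$$

The third lemma is our main algorithm.

**Lemma 2.8** (One-qubit extension). *Let $K$ be Hermitian with $\|K\|\le1$, acting on $m$ qubits divided into a register $\mathsf L$ and a single qubit $\mathsf C$. Let $\beta\ge0$, $0<\delta<1$ and $\tilde\rho=e^{-\beta K}/\operatorname{tr}e^{-\beta K}$. There is a circuit $U$ with $\operatorname{poly}(m,\beta,1/\delta)$ gates and calls to controlled $e^{\pm iK}$ such that every state $\rho$ with $\|\rho-\tilde\rho\|_1\le\delta^2$ satisfies*
$$\Big\|\,U\,\big|\sqrt{\operatorname{tr}_{\mathsf C}\rho}\,\big\rangle\!\big\rangle_{\mathsf{LL'}}|0\rangle-\big|\sqrt\rho\,\big\rangle\!\big\rangle_{\mathsf{LCL'C'}}|0\rangle\Big\|\le\sqrt{6\delta}.$$
*The circuit acts on $\mathsf L$ and on fresh qubits, which include $\mathsf C$ and $\mathsf C'$. It does not touch $\mathsf L'$.*

These three lemmas are proved in Section 3.

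### 2.3 Implications for quantum extrapolation

The objects below are indexed by a security parameter $\lambda$ and given by circuits computable in time $\operatorname{poly}(\lambda)$. Adversaries have polynomial size.

**Definition 2.9** ([BCQ23]). States $\xi_0,\xi_1$ form an *EFI pair* if $D(\xi_0,\xi_1)\ge1/\operatorname{poly}(\lambda)$ for large $\lambda$, and every adversary distinguishes them with negligible advantage.

**Definition 2.10** ([QRZ25]). An *extrapolation problem* is a pure state $\psi$ on $\mathsf{AB}$. An adversary $\Lambda$ from $\mathsf B$ to $\mathsf A'$ has *error*
$$1-\langle\!\langle\sqrt{\psi_{\mathsf A}}|\,(\mathrm{id}\otimes\Lambda)(\psi)\,|\sqrt{\psi_{\mathsf A}}\rangle\!\rangle .$$

**Definition 2.11.** An *inversion problem* is a pure state $\phi$ on $\mathsf{RS}$ together with an isometry $V$ from $\mathsf S$ to $\mathsf{BE}$. Put $\sigma=\phi_{\mathsf S}$, $\mathcal N(\cdot)=\operatorname{tr}_{\mathsf E}V(\cdot)V^\dagger$ and $\tau=\mathcal N(\sigma)$. The *Petz map* [Pet88] is
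$$\mathcal P(\cdot)=\sigma^{1/2}\mathcal N^\dagger\big(\tau^{-1/2}(\cdot)\tau^{-1/2}\big)\sigma^{1/2},$$
with inverses taken on supports. An adversary $\Lambda$ from $\mathsf B$ to $\mathsf S$ has *error* $D\big((\mathrm{id}\otimes\Lambda\mathcal N)(\phi),(\mathrm{id}\otimes\mathcal P\mathcal N)(\phi)\big)$.

For classical priors and channels, $\mathcal P$ samples from the posterior. A problem of either kind is *weakly hard* if there is a polynomial $q$ such that every adversary has error at least $1/q(\lambda)$ for all large $\lambda$. It is *strongly hard* if every adversary has error $1-\operatorname{negl}(\lambda)$.

**Theorem 2.12.** *A polynomial-time algorithm takes a circuit of size $N$ for a pure state $\psi$ on $\mathsf{AB}$, and integers $q,k$ in unary. It outputs circuits for states $\xi_0,\xi_1$ with $D(\xi_0,\xi_1)\ge1-2^{-k}$ and the following property. If an adversary of size $T$ distinguishes them with advantage $\mu\ge2^{1-k}$, then an adversary of size $\operatorname{poly}(N,q,k,T,1/\mu)$ extrapolates $\psi$ with error at most $1/q$.*

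**Theorem 2.13.** *If a weakly hard extrapolation problem exists, then EFI pairs exist.*

*Proof.* Let $q$ witness weak hardness, and apply Theorem 2.12 with parameters $2q(\lambda)$ and $k=\lambda$. An adversary with inverse-polynomial advantage for infinitely many $\lambda$ would give an extrapolator with error at most $1/(2q(\lambda))$ for infinitely many $\lambda$. ∎

**Theorem 2.14.** *The following are equivalent:*

* *(a) EFI pairs exist;*
* *(b) a weakly hard extrapolation problem exists;*
* *(c) a strongly hard extrapolation problem exists;*
* *(d) a weakly hard inversion problem exists;*
* *(e) a strongly hard inversion problem exists.*

By [Yan22, BCQ23], each of these is also equivalent to the existence of quantum bit commitments. Theorems 2.12 and 2.14 are proved in Section 4.

## 3 Structural analysis of states

### 3.1 Pseudoentropy gives a pair

*Proof of Lemma 2.6.* Pad the states with zeros so that all have $m$ qubits, where $m$ is a power of two. Index the Pauli operators as $P_z$ with $z\in\{0,1\}^{2m}$.

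For a state $\rho$, define a channel $W_\rho$ as follows. On input $x$, choose $j\in[2m]$ uniformly, choose $z$ uniformly subject to $z_j=x$, and output $(j,\ z_{<j},\ P_z\rho P_z^\dagger)$. For uniform $z$, the masked state is maximally mixed, and its joint entropy with $z$ is $2m+S(\rho)$. The chain rule therefore gives
$$H(W_\rho)=\frac{m+S(\rho)}{2m}.\tag{1}$$

Put $\ell=5(k+t+\lceil\log r\rceil)$. Choose $t=O(\log(2mrk/\gamma))$ so that Corollary 2.4 applies to the gap $\gamma/(2m)$ and so that $2\ell\theta_t\le2^{-k}$. The channels $W_{\rho_i}^w$, for $i\in[r]$ and $w\in\{+,-\}^t$, are our *candidates*. There are $R=r2^t$ of them, and each has a circuit of polynomial size.

We do not know which candidate is good, so we combine them, following the combiner of [HKNY24]. For a candidate $V$, let $|v_x\rangle$ be the purification of $V(x)$ produced by its circuit. Define the dual channel [Ren18, HMY23] by letting $V^\perp(y)$ be the state
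$$\big(|0\rangle|v_0\rangle+(-1)^y|1\rangle|v_1\rangle\big)/\sqrt2$$
with the output register of $V$ traced out. Then $V^\perp(0)-V^\perp(1)=|0\rangle\langle1|\otimes E+|1\rangle\langle0|\otimes E^\dagger$, where $E$ is the corresponding partial trace of $|v_0\rangle\langle v_1|$. By Uhlmann's theorem,
$$D(V^\perp)=\|E\|_1=F(V).\tag{2}$$

Let $\hat V(x)=(V(x)\otimes V^\perp(x))^{\otimes\ell}$. Number the candidates $V_1,\dots,V_R$ and set
$$\xi_x=\mathop{\mathbb E}_{x_1+\dots+x_R=x}\ \bigotimes_{a=1}^R\hat V_a(x_a).$$
Since $\xi_0-\xi_1=2^{1-R}\bigotimes_a(\hat V_a(0)-\hat V_a(1))$, we have $D(\xi_0,\xi_1)=\prod_aD(\hat V_a)$.

For part 1, equation (2) gives $D(V)+D(V^\perp)\ge1$. So one of $V,V^\perp$ has trace distance at least $1/2$, and hence fidelity at most $\sqrt3/2$. Thus $D(\hat V)\ge1-(\sqrt3/2)^\ell\ge1-2^{-k}/R$ for every candidate, and part 1 follows.

For part 2, equation (1) and Corollary 2.4 give a word $w$ such that $V=W^w_{\rho_i}$ and $\tilde V=W^w_{\tilde\rho}$ satisfy $F(V)\le\theta_t$ and $D(\tilde V)\le\theta_t$. Form $\tilde\xi_x$ from $\xi_x$ by replacing the $\ell$ factors $V$ of this candidate with $\tilde V$, leaving its factors $V^\perp$ unchanged. By the product formula and (2),
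$$D(\tilde\xi_0,\tilde\xi_1)\le\ell\big(D(\tilde V)+D(V^\perp)\big)\le2\ell\theta_t\le2^{-k}.$$

A single circuit of polynomial size produces $\xi_x$ from $\ell2^t$ copies of $\rho_i$, and $\tilde\xi_x$ from as many copies of $\tilde\rho$. Let $p\ge2\ell2^t$ bound its size for all $i,w,x$. Replace the copies one at a time, supplying the others as advice. This shows that $\xi_x$ and $\tilde\xi_x$ are $(T,\ell2^t\nu)$-indistinguishable. The triangle inequality gives part 2. ∎

### 3.2 Gibbs models for all states

*Proof of Lemma 2.7.* Use natural logarithms, which only strengthens the entropy bound. For Hermitian $A$ let $\rho_A=e^{-A}/\operatorname{tr}e^{-A}$ and
$$\Psi(A)=\operatorname{tr}\rho A+\ln\operatorname{tr}e^{-A}=S(\rho)+S(\rho\|\rho_A)\ge0 .$$
The derivative of $\Psi$ at $A$ in direction $O$ is $\operatorname{tr}O(\rho-\rho_A)$.

Minimize $\Psi(\beta K)+\nu\beta$ over $\beta\ge0$ and $K\in\mathcal O_T$. The value at $\beta=0$ is $m\ln2$, so by compactness the minimum is attained, with $\beta\le m/\nu$. Let $\tilde\rho=\rho_{\beta K}$ at a minimizer.

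For $O\in\mathcal O_T$ and $u>0$, convexity gives $\beta K+uO\in(\beta+u)\mathcal O_T$. Minimality, with $u\to0$, yields $\operatorname{tr}O(\rho-\tilde\rho)+\nu\ge0$. As $\mathcal O_T$ is closed under negation, the two states are $(T,\nu)$-indistinguishable.

If $\beta>0$, the derivative of the objective in $\beta$ vanishes. Hence $\beta\operatorname{tr}K(\tilde\rho-\rho)=\beta\nu\ge0$, and this also holds when $\beta=0$. Therefore
$$S(\tilde\rho)=\beta\operatorname{tr}\tilde\rho K+\ln\operatorname{tr}e^{-\beta K}\ \ge\ \Psi(\beta K)=S(\rho)+S(\rho\|\tilde\rho).$$
Pinsker's inequality completes the proof. ∎

### 3.3 Extending a Gibbs state by one qubit

We first show that the resolvent of a compressed matrix can be replaced, at any given scale, by one of polynomial condition number.

**Lemma 3.1.** *Let $Y$ be Hermitian, let $Q$ be an orthogonal projector, and put $X=QYQ$. Let $s>0$, $0<\eta\le1$ and $\Gamma=\eta^{-3}$. Obtain $Y_s$ from $Y$ by clipping its eigenvalues to $[-\Gamma s,\Gamma s]$, and define*
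$$N_s=s+Q\big(\eta|Y_s|+iY_s\big)Q,\qquad R_s=sN_s^{-1},\qquad R_s^0=s(s+iX)^{-1}.$$
*Then $\|R_s\|\le1$, and both $\|(R_s-R^0_s)X\|_2$ and $\|(R_s-R_s^0)^\dagger X\|_2$ are at most $2\eta\|Y\|_2$.*

*Proof.* The Hermitian part of $N_s$ is $s+\eta Q|Y_s|Q\succeq s$. So $N_s$ is invertible and $\|R_s\|\le1$. Taking Hermitian parts in $R_sN_sR_s^\dagger=sR_s^\dagger$ gives
$$R_s\big(s+\eta Q|Y_s|Q\big)R_s^\dagger\preceq s .$$
Let $\Pi$ project onto the eigenvectors of $Y$ with eigenvalue outside $[-\Gamma s,\Gamma s]$. Since $|Y_s|\succeq\Gamma s\,\Pi$, we obtain
$$\|R_sQ\Pi\|\le(\eta\Gamma)^{-1/2}=\eta.\tag{3}$$

The resolvent identity, together with $Y-Y_s=\Pi(Y-Y_s)$, gives
$$(R_s-R_s^0)X=R_sQ\Big(i\,\Pi(Y-Y_s)-\eta|Y_s|\Big)Q\,(s+iX)^{-1}X .$$
We have $\|(s+iX)^{-1}X\|\le1$, and both $\|Y-Y_s\|_2$ and $\|Y_s\|_2$ are at most $\|Y\|_2$. By (3), each of the two terms has Hilbert–Schmidt norm at most $\eta\|Y\|_2$.

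Replacing $Y$ by $-Y$ replaces $R_s$ and $R_s^0$ by their adjoints, and proves the second bound. ∎

*Proof of Lemma 2.8.* Let $J$ be the isometry from $\mathsf L$ to $\mathsf{LCC'}$ that appends $(|00\rangle+|11\rangle)/\sqrt2$. For a matrix $A$ on $\mathsf{LC}$ put $A^\flat=\sqrt2\,(A\otimes I_{\mathsf C'})J$. This matrix has the same entries as $A$, with the column index of $\mathsf C$ moved to the row index of $\mathsf C'$. In particular $|A^\flat\rangle\!\rangle=|A\rangle\!\rangle$, up to the order of registers.

Put $G=\sqrt{\tilde\rho}$. Our goal is to implement a contraction that approximately maps $\sqrt{\operatorname{tr}_{\mathsf C}\tilde\rho}$ to $G^\flat$ by left multiplication.

**Step 1: a sign function.** Add a flag qubit and define
$$Y=G\otimes I_{\mathsf C'}\otimes\sigma_x,\qquad Q=JJ^\dagger\otimes|0\rangle\langle0|+I\otimes|1\rangle\langle1| .$$
With $M=(G\otimes I_{\mathsf C'})JJ^\dagger$, we have
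$$X=QYQ=M\otimes|1\rangle\langle0|+M^\dagger\otimes|0\rangle\langle1|,\qquad |M|=J\sqrt{\tfrac12\operatorname{tr}_{\mathsf C}\tilde\rho}\;J^\dagger.\tag{4}$$
Also $\|X\|_2\le\|Y\|_2=2$. Since $\tilde\rho\succeq e^{-2\beta}2^{-m}I$, every nonzero eigenvalue $x$ of $X$ satisfies $-(\beta+m)\le\ln|x|\le0$.

Choose
$$h=\frac\delta{16},\qquad\kappa=\Big\lceil\frac{\beta+m+\ln(1/h)}h\Big\rceil,\qquad\eta=\frac1{2\kappa+1},\qquad s_j=e^{jh}.$$
Using the resolvents of Lemma 3.1, define the Hermitian matrix
$$P=\frac{2h}\pi\sum_{|j|\le\kappa}\frac{R_{s_j}^\dagger-R_{s_j}}{2i}.$$
The same expression with $R^0$ in place of $R$ equals $f(X)$, where $f(0)=0$ and otherwise
$$f(x)=\operatorname{sgn}(x)\,\frac h\pi\sum_{|j|\le\kappa}\operatorname{sech}(jh-\ln|x|).$$

The function $\operatorname{sech}$ has integral $\pi$ and total variation 2. So the Riemann sum $h\sum_{j\in\mathbb Z}\operatorname{sech}(jh-\ln|x|)$ is within $2h$ of $\pi$. On the nonzero spectrum of $X$, each omitted tail contributes at most $2e^{-(\kappa h-\beta-m)}\le2h$. Hence $|f(x)-\operatorname{sgn}x|\le6h/\pi\le2h$ there. By Lemma 3.1,
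$$\|(P-\operatorname{sgn}X)X\|_2\le2h\cdot2+\frac{2h}\pi(2\kappa+1)\cdot4\eta\le\frac\delta2.\tag{5}$$

**Step 2: a contraction.** The norm of $P$ may exceed 1. Let $\bar P$ be $P$ with its eigenvalues clipped to $[-1,1]$. Clipping does not increase the distance of a real number from $1$ or from $-1$. So for any vector $v$ and either sign, $\|(\bar P\mp I)v\|\le\|(P\mp I)v\|$.

Evaluate the Hilbert–Schmidt norm in an eigenbasis of $X$. It follows that (5) also holds for $\bar P$. Multiplying on the right by $\operatorname{sgn}X$ gives $\|\bar P|X|-X\|_2\le\delta/2$.

Take the $\langle1|\cdot|0\rangle$ block on the flag, multiply on the right by $\sqrt2J$, and use (4). The contraction $\Theta=\langle1|\bar P|0\rangle J$ then satisfies
$$\big\|\Theta\sqrt{\operatorname{tr}_{\mathsf C}\tilde\rho}-G^\flat\big\|_2\le\delta/\sqrt2.\tag{6}$$

**Step 3: the circuit.** We use accessible matrices, as defined in Appendix C. The matrix $\sin K$ is a linear combination of $e^{\pm iK}$, and $\arcsin$ is Lipschitz on $[-\sin1,\sin1]$. So $K$ is accessible.

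For each $s=s_j$, the matrix $\min\{G/s,\Gamma\}$ is a function of $K$ that is bounded by $\Gamma$ and has Lipschitz constant at most $\beta\Gamma/2$. It is therefore accessible. The numbers $s$ and $\operatorname{tr}e^{-\beta K}$ enter only through the choice of this function, which is built into the circuit.

Tensoring with $I\otimes\sigma_x$ and with $I\otimes I$ gives $Y_s/s$ and $|Y_s|/s$. The projector $Q$ is accessible too, and hence so is $A=N_s/s$. As $AA^\dagger\succeq I$ and $1/x$ is Lipschitz on $[1,\infty)$, the matrix $R_s=A^\dagger(AA^\dagger)^{-1}$ is accessible. So is $P$. Clipping is odd, 1-Lipschitz and bounded by 1, so $\bar P$ can be encoded with normalization 1 and error $\delta/4$.

The circuit $U$ applies $J$, appends the flag, runs this encoding, and flips the flag. Let $\hat\Theta$ be its block on which the flag and ancillas end in $|0\rangle$. This is a contraction with $\|\hat\Theta-\Theta\|\le\delta/4$. Thus (6) holds for $\hat\Theta$ with right side $\delta$.

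**Step 4: from $\tilde\rho$ to $\rho$.** By the Powers–Størmer inequality, both $\|\sqrt\rho-G\|_2$ and $\|\sqrt{\operatorname{tr}_{\mathsf C}\rho}-\sqrt{\operatorname{tr}_{\mathsf C}\tilde\rho}\|_2$ are at most $\delta$. Therefore
$$\big\|\hat\Theta\sqrt{\operatorname{tr}_{\mathsf C}\rho}-(\sqrt\rho)^\flat\big\|_2\le3\delta .$$
So the two unit vectors in the statement have an inner product with real part at least $1-3\delta$. Their distance is at most $\sqrt{6\delta}$. ∎

## 4 Extrapolation and inversion from one-qubit steps

### 4.1 The reduction

*Proof of Theorem 2.12.* Let $\mathsf A$ consist of qubits $\mathsf A_1,\dots,\mathsf A_n$. Let $\rho_j$ be the marginal of $\psi$ on $\mathsf B\mathsf A_1\cdots\mathsf A_j$, for $0\le j\le n$. Put $\delta=1/(24n^2q^2)$ and $\gamma=\delta^4/2$. Obtain $\xi_0,\xi_1$ and $p$ by applying Lemma 2.6 to $\rho_1,\dots,\rho_n$, increasing $p$ if necessary so that $p\ge N$.

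Suppose an adversary of size $T$ has advantage $\mu\ge2^{1-k}$, and set $\nu=\mu/(4p)$. Lemma 2.7 gives, for each $j$, a Gibbs state $\tilde\rho_j$ that is $(T+p,\nu)$-indistinguishable from $\rho_j$. Its Hamiltonian is some $K_j\in\mathcal O_{T+p}$, and its inverse temperature is at most $N/\nu$.

If $S(\tilde\rho_j)\ge S(\rho_j)+\gamma$ for some $j$, then Lemma 2.6 bounds the advantage by $p\nu+2^{-k}\le3\mu/4$, a contradiction. The entropy bound of Lemma 2.7 therefore gives
$$\|\rho_j-\tilde\rho_j\|_1\le\delta^2\qquad(1\le j\le n).$$

Apply the circuits of Lemma 2.8 for $j=1,\dots,n$ in turn, with fresh ancillas. The $j$-th circuit creates qubits $\mathsf C_j,\mathsf C_j'$, where $\mathsf C_j$ plays the role of $\mathsf A_j$ in $\rho_j$. Together they map $|\sqrt{\rho_0}\rangle\!\rangle_{\mathsf{BB'}}$ to within $n\sqrt{6\delta}=1/(2q)$ of
$$|\sqrt{\rho_n}\rangle\!\rangle=|\psi\rangle_{\mathsf{CB}}\otimes|\bar\psi\rangle_{\mathsf{C'B'}},$$
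without touching $\mathsf B'$. The equality holds because $\rho_n$ is pure.

Write $|\psi\rangle=\sum_i\alpha_i|a_i\rangle|b_i\rangle$. The partial isometry $\sum_i|a_i\rangle\langle\bar b_i|$ from $\mathsf B'$ to $\mathsf A$ commutes with the circuits. It sends $|\sqrt{\rho_0}\rangle\!\rangle=\sum_i\alpha_i|b_i\rangle|\bar b_i\rangle$ to $|\psi\rangle_{\mathsf{AB}}$. It sends $|\bar\psi\rangle_{\mathsf{C'B'}}$ to
$$\sum_i\alpha_i|a_i\rangle_{\mathsf A}|\bar a_i\rangle_{\mathsf C'}=|\sqrt{\psi_{\mathsf A}}\rangle\!\rangle .$$
So running the circuits on the actual register $\mathsf B$, and returning $\mathsf C'$, gives a state within trace distance $1/(2q)$ of the target.

Finally, simulate the calls to $e^{\pm iK_j}$ by Lemma C.2, with total trace-distance error $1/(2q)$. The resulting adversary has size $\operatorname{poly}(N,q,k,T,1/\mu)$ and error at most $1/q$. ∎

### 4.2 The equivalences

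For $|\psi\rangle=\sum_i\alpha_i|a_i\rangle|b_i\rangle$ with all $\alpha_i>0$, the ideal extrapolation map is
$$E_\psi=\sum_i|\bar a_i\rangle\langle b_i|=\sum_a|a\rangle\,\langle\psi|\big(|a\rangle\otimes\psi_{\mathsf B}^{-1/2}\big),$$
where $a$ runs over the computational basis.

Given an inversion problem $(\phi,V)$, let $|\psi\rangle=(I\otimes V)|\phi\rangle$, viewed as an extrapolation problem with $\mathsf A=\mathsf{RE}$. Substituting in the second formula gives
$$E_\psi=\sum_eE_\phi L_e\otimes|e\rangle_{\mathsf E'},\qquad L_e=\sigma^{1/2}V^\dagger\big(\tau^{-1/2}\otimes|e\rangle\big).\tag{7}$$
The $L_e$ are Kraus operators for $\mathcal P$, and $E_\phi^\dagger E_\phi L_e=L_e$. So $\mathcal P$ consists of applying $E_\psi$, then applying $E_\phi^\dagger$ to $\mathsf R'$, then discarding $\mathsf E'$.

*Proof of Theorem 2.14.* Strong hardness implies weak hardness, and (b) implies (a) by Theorem 2.13. Two implications remain.

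**(d) implies (b).** Let $(\phi,V)$ be weakly hard with polynomial $q$, and put $\varepsilon=1/(16q^2)$. Suppose the extrapolation problem $\phi\otimes\psi$ is not weakly hard. Then for infinitely many $\lambda$ it has an extrapolator of polynomial size and error at most $\varepsilon$. The same is true of each factor, since an adversary can prepare the other factor itself.

Write the extrapolator for $\phi$ as a unitary $U$ with purified advice $|\omega\rangle$. There is a unit vector $|g\rangle$ with
$$\big\|U|\phi\rangle|\omega\rangle-|\sqrt{\phi_{\mathsf R}}\rangle\!\rangle|g\rangle\big\|\le\sqrt{2\varepsilon}.$$
Thus the maps $U^\dagger(\,\cdot\otimes|g\rangle)$ and $E_\phi^\dagger\otimes|\omega\rangle$, acting on $\mathsf R'$, differ by at most $\sqrt{2\varepsilon}$ on $|\sqrt{\phi_{\mathsf R}}\rangle\!\rangle$. The norm of this difference depends only on the marginal of the input vector on $\mathsf R'$. The vector $|\sqrt{\psi_{\mathsf{RE}}}\rangle\!\rangle$ has the same marginal, namely $\bar\phi_{\mathsf R}$, so the bound holds for it too.

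Now run the extrapolator for $\psi$, apply $U^\dagger$ to $\mathsf R'$ with advice $|g\rangle$, and output $\mathsf S$. By (7), the inversion error is at most $\sqrt\varepsilon+\sqrt{2\varepsilon}<1/q$. This contradicts weak hardness.

**(a) implies (c) and (e).** That commitments give hard extrapolation problems is due to [QRZ25]. We give an argument covering both problems.

Take an EFI pair. By passing to tensor powers, assume $F(\xi_0,\xi_1)\le2^{-\lambda}$. Let $|v_x\rangle$ purify $\xi_x$, with a copy of $x$ in the purifying register. Let $\phi$ consist of $\lambda$ EPR pairs, and let $V|x\rangle=\bigotimes_i|v_{x_i}\rangle$.

By the calculation behind (2), deleting the entries of $\psi_{\mathsf{RE}}$ that are off-diagonal in $\mathsf R$ changes it by at most $\lambda2^{-\lambda}$ in trace norm. For the resulting block-diagonal state, measuring $\mathsf R$ and $\mathsf R'$ in the canonical purification always gives equal strings. By Powers–Størmer, the target $|\sqrt{\psi_{\mathsf{RE}}}\rangle\!\rangle$ passes this equality test with probability at least $1-\lambda2^{-\lambda}$. Here $E_\phi$ is the identity, so by (7) the target of the inversion problem passes with the same probability.

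An adversary passes the test only by recovering a uniform $x$ from $\bigotimes_i\xi_{x_i}$. A hybrid argument replaces this state by $\xi_0^{\otimes\lambda}$, so it succeeds with probability at most $2^{-\lambda}+\operatorname{negl}(\lambda)$. In both problems its output is therefore at trace distance $1-\operatorname{negl}(\lambda)$ from the target, and its overlap with the pure target is negligible. ∎

## References

* [Arı09] E. Arıkan. Channel polarization. *IEEE Trans. Inf. Theory*, 2009.
* [AT09] E. Arıkan, E. Telatar. On the rate of channel polarization. ISIT 2009.
* [BCQ23] Z. Brakerski, R. Canetti, L. Qian. On the computational hardness needed for quantum cryptography. ITCS 2023.
* [BEM+23] J. Bostanci, Y. Efron, T. Metger, A. Poremba, L. Qian, H. Yuen. Unitary complexity and the Uhlmann transformation problem. arXiv:2306.13073.
* [BGN+18] J. Błasiok, V. Guruswami, P. Nakkiran, A. Rudra, M. Sudan. General strong polarization. STOC 2018.
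* [BGS18] J. Błasiok, V. Guruswami, M. Sudan. Polar codes with exponentially small error at finite block length. RANDOM 2018.
* [BJ24] R. Batra, R. Jain. Commitments are equivalent to statistically-verifiable one-way state generators. FOCS 2024.
* [BQSY24] J. Bostanci, L. Qian, N. Spooner, H. Yuen. An efficient quantum parallel repetition theorem and applications. STOC 2024.
* [CCC+25] B. Cavalar, B. Chen, A. Coladangelo, M. Gray, Z. Hu, Z. Ji, X. Li. A meta-complexity characterization of minimal quantum cryptography. arXiv:2510.07859.
* [CCL+17] Y.-H. Chen, K.-M. Chung, C.-Y. Lai, S. Vadhan, X. Wu. Computational notions of quantum min-entropy. Preprint, 2017.
* [GLM+22] A. Gilyén, S. Lloyd, I. Marvian, Y. Quek, M. Wilde. Quantum algorithm for Petz recovery channels and pretty good measurements. *Phys. Rev. Lett.*, 2022.
* [GSLW19] A. Gilyén, Y. Su, G. H. Low, N. Wiebe. Quantum singular value transformation and beyond. STOC 2019.
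* [HILL99] J. Håstad, R. Impagliazzo, L. Levin, M. Luby. A pseudorandom generator from any one-way function. *SIAM J. Comput.*, 1999.
* [HKNY24] T. Hiroka, F. Kitagawa, R. Nishimaki, T. Yamakawa. Robust combiners and universal constructions for quantum cryptography. TCC 2024.
* [HMY23] M. Hhan, T. Morimae, T. Yamakawa. From the hardness of detecting superpositions to cryptography. Eurocrypt 2023.
* [IL89] R. Impagliazzo, M. Luby. One-way functions are essential for complexity based cryptography. FOCS 1989.
* [IL90] R. Impagliazzo, L. Levin. No better ways to generate hard NP instances than picking uniformly at random. FOCS 1990.
* [KT24] D. Khurana, K. Tomer. Commitments from quantum one-wayness. STOC 2024.
* [KT25] D. Khurana, K. Tomer. Founding quantum cryptography on quantum advantage. STOC 2025.
* [LMR14] S. Lloyd, M. Mohseni, P. Rebentrost. Quantum principal component analysis. *Nature Physics*, 2014.
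* [LRS15] J. Lee, P. Raghavendra, D. Steurer. Lower bounds on the size of semidefinite programming relaxations. STOC 2015.
* [Pet88] D. Petz. Sufficiency of channels over von Neumann algebras. *Quart. J. Math.*, 1988.
* [QRZ25] L. Qian, J. Raizes, M. Zhandry. Hard quantum extrapolations in quantum cryptography. Eurocrypt 2025. arXiv:2409.16516.
* [Ren18] J. Renes. Duality of channels and codes. *IEEE Trans. Inf. Theory*, 2018.
* [SV03] A. Sahai, S. Vadhan. A complete problem for statistical zero knowledge. *J. ACM*, 2003.
* [TTV09] L. Trevisan, M. Tulsiani, S. Vadhan. Regularity, boosting, and efficiently simulating every high-entropy distribution. CCC 2009.
* [VZ12] S. Vadhan, C. J. Zheng. Characterizing pseudoentropy and simplifying pseudorandom generator constructions. STOC 2012.
* [WG13] M. Wilde, S. Guha. Polar codes for classical-quantum channels. *IEEE Trans. Inf. Theory*, 2013.
* [Yan22] J. Yan. General properties of quantum bit commitments. Asiacrypt 2022.

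## A Local to global exponential polarization

The proof has the two phases of [BGS18]. A potential function first makes $Z$ exponentially small. Repeated squaring, as in [AT09], then makes it doubly exponentially small.

*Proof of Theorem 2.3.* Let $Z_t$ be the value of $Z$ after $t$ independent uniform transforms, and put $\varphi_t=\min\{1,4\sqrt{Z_t}\}$.

**First phase.** If $\varphi_t<1$, then $Z_t<1/16$. By strong suction, the conditional expectation of $\varphi_{t+1}$ is at most
$$\varphi_t\cdot\frac{\sqrt{Z_t}+\sqrt2}2\le\frac56\varphi_t .$$
Since $\varphi\le1$ always, $\varphi_t$ is a supermartingale. If $\varphi_t=1$, escape from the middle gives $\varphi_{t+5}\le1/2$ with conditional probability at least $1/32$.

In either case the conditional expectation of $\varphi_{t+5}$ is at most $\frac{63}{64}\varphi_t$. Hence $\mathbb E\varphi_u\le2\cdot2^{-au}$ for all $u$, with $a=1/250$. By Markov's inequality,
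$$\Pr[Z_u>2^{-au}]\le2\cdot2^{-au/2}.$$

**Second phase.** Put $v=\lfloor at/4\rfloor$ and $u=t-v$. We may assume $v\ge1$, since bounded $t$ is covered by enlarging $C$. Write $L_i=\log_2(1/Z_i)$, allowing the value $\infty$, and condition on a history with $L_u\ge au\ge3v$.

At each of the last $v$ steps, strong suction designates a sign, determined by the past, that at least doubles $L$. The other sign lowers $L$ by at most 1. By induction, after $d$ steps of the first kind and $e$ of the second, in any order,
$$L\ge2^d(L_u-e).$$
The final value of $d$ is binomial with parameters $v$ and $1/2$. By Hoeffding's inequality, $d\ge v/4$ except with probability $e^{-v/8}$, and in that case $L_t\ge2^{v/4}$.

Thus $Z_t\le2^{-2^{v/4}}$ except with probability $2\cdot2^{-au/2}+e^{-v/8}$. Both $u$ and $v$ are $\Omega(t)$ with absolute constants, which proves the theorem. ∎

## B Local behavior of the Arıkan martingale

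*Proof of Lemma 2.2.* Write $F=F(W)$ and $D=D(W)$. Part 1 is the chain rule for conditional entropy, applied to the bijection $(u,v)\mapsto(u+v,v)$.

For part 2, let $h_2$ denote binary entropy, so that $h_2(x)\le2\sqrt x$. The optimal measurement errs with probability $(1-D)/2\le F/2$. Data processing and Fano's inequality give $H(W)\le h_2(F/2)$.

Next, $1-H(W)$ is the Holevo information of $W$. It is at most that of two purifications with overlap $F$, which equals $h_2((1-F)/2)\le h_2(D/2)$.

Part 3 follows from four relations, familiar from [SV03, WG13]:
$$F(W^+)=F^2,\qquad F(W^-)\le2F,\qquad D(W^-)=D^2,\qquad D(W^+)\le2D.$$
The first holds by multiplicativity of fidelity, and the last by the triangle inequality, in each block $u$. The third follows from $W^-(0)-W^-(1)=\frac12(W(0)-W(1))^{\otimes2}$.

For the second, let $A_i,B_j$ be positive semidefinite. Then $F(\sum_iA_i,\sum_jB_j)$ is the trace norm of the block matrix $(\sqrt{A_i}\sqrt{B_j})_{i,j}$, so it is at most $\sum_{i,j}F(A_i,B_j)$. For $W^-$ this sum has four terms, each equal to $F/2$.

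For part 4, if $D\le1/2$, then five minus transforms give trace distance at most $2^{-32}$. Otherwise $F\le\sqrt3/2$, and five plus transforms give fidelity at most $(3/4)^{16}<1/64$. ∎

## C Standard inequalities and circuit constructions

For states $\rho,\sigma$ we use the following.

* Fuchs–van de Graaf: $1-F\le D\le\sqrt{1-F^2}$.
* Powers–Størmer: $\|\sqrt\rho-\sqrt\sigma\|_2^2\le\|\rho-\sigma\|_1$.
* Pinsker, in nats: $S(\rho\|\sigma)\ge\frac12\|\rho-\sigma\|_1^2$.

A circuit $U$ *encodes* a matrix $A$ with *normalization* $\alpha$ if $A=\alpha\langle0|U|0\rangle$, where $|0\rangle$ is a state of the ancillas. In the next lemma arbitrary two-qubit gates are allowed. They can be compiled at the end by the Solovay–Kitaev theorem.

**Lemma C.1** ([GSLW19]). *Suppose $A_1,\dots,A_r$ are encoded with normalizations $\alpha_1,\dots,\alpha_r$.*

1. *The matrices $A_1^\dagger$, $A_1A_2$ and $\sum_ic_iA_i$ can be encoded with normalizations $\alpha_1$, $\alpha_1\alpha_2$ and $\sum_i|c_i|\alpha_i$, with polynomial overhead.*
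2. *Suppose $A_1$ is Hermitian. Let $g$ be a real polynomial of degree $d$, either even or odd, with $|g|\le1$ on $[-1,1]$. Then $g(A_1/\alpha_1)$ can be encoded with normalization 1, with overhead polynomial in $d$.*

In the setting of Lemma 2.8, call $A$ *accessible* if there is $\alpha\le\operatorname{poly}(m,\beta,1/\delta)$ with the following property. For every $\varepsilon>0$, some matrix within $\varepsilon$ of $A$ in operator norm is encoded with normalization $\alpha$, using $\operatorname{poly}(m,\beta,1/\delta,1/\varepsilon)$ gates and calls to controlled $e^{\pm iK}$.

By part 1, accessibility is preserved by adjoints, by products of two matrices, and by linear combinations with polynomially many, polynomially bounded coefficients.

It is also preserved by applying a real function $f$ to a Hermitian matrix, provided the supremum and Lipschitz constant of $f$ are polynomially bounded on an interval containing the spectrum. To see this, extend $f$ by constants, approximate it by a polynomial using Jackson's theorem, and apply part 2 to the rescaled even and odd parts. If $f$ is odd and $|f|\le1$, only the odd part is needed, and the normalization is 1.

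Errors grow by at most a polynomial factor in this step. Indeed, we may replace the encoded matrix by its Hermitian part, and Chebyshev polynomials satisfy $\|T_j(A)-T_j(A')\|\le j^2\|A-A'\|$ for Hermitian contractions. Section 3.3 nests these operations only a constant number of times.

The last lemma uses the sample-based simulation method of [LMR14].

**Lemma C.2.** *If $K\in\mathcal O_T$, then an adversary of size $\operatorname{poly}(T,1/\varepsilon)$ implements controlled $e^{\pm iK}$ within $\varepsilon$ in diamond norm.*

*Proof.* A convex combination of adversaries is implemented by a universal circuit $U$ of size $\operatorname{poly}(T)$. Its advice $\omega$ holds a random circuit description, a sign, and that circuit's advice. Thus $K=\operatorname{tr}_{\rm adv}[(I\otimes\omega)O]$, where $O=U^\dagger\sigma_zU$ and $\sigma_z$ acts on the output qubit.

Apply controlled $e^{\pm iO/r}=U^\dagger e^{\pm i\sigma_z/r}U$ with a fresh copy of $\omega$, and discard that copy. This channel agrees to first order in $1/r$ with conjugation by controlled $e^{\pm iK/r}$. Each of the two has a Taylor remainder of diamond norm at most $2/r^2$. Repeating $r$ times gives error at most $4/r$. Take $r=\lceil8/\varepsilon\rceil$ and compile the rotations with total error $\varepsilon/2$. ∎
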